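\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Jac}{Jac}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathcal{P}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{ansatz}{Ansatz}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\title[Lagrangian Translators from Branched Covers]{Almost-Calibrated Lagrangian Translating Solitons in $\C^m$ from Branched Covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

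\begin{document}

\begin{abstract}
We construct complete, smooth, exact, almost-calibrated Lagrangian translating solitons in $\C^m$ from any special Lagrangian cone in $\C^{m-1}$ with smooth link. They have any number of wings, with prescribed Lagrangian angles. For every symmetry group that is admissible in the sense of Su--Wood, we obtain embedded examples.

We also classify the simply connected almost-calibrated translators in $\C^2$ with bounded area ratios: each is determined by a complex polynomial and a list of angles. We deduce that an exact almost-calibrated translator is not determined by its blow-down, which answers a question of Neves--Tian.
\end{abstract}

\maketitle

\section{Introduction}

Lagrangian mean curvature flow is a natural tool for finding special Lagrangian submanifolds, and the main obstacle to using it is the formation of singularities. In the zero-Maslov case these are never of Type I \cite{Neves}, and the expected models for them are special Lagrangians and translating solitons in $\C^m$. A model arising from an almost-calibrated flow is again almost-calibrated. The translators that matter most are therefore those which are complete, smooth and almost-calibrated, and have bounded area ratios.

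Such translators are scarce. To our knowledge, the only known ones with non-constant Lagrangian angle are those of Joyce--Lee--Tsui \cite{JLT} and their products with special Lagrangians. Lotay--Schulze--Sz\'ekelyhidi \cite{LSS} proved that an exact almost-calibrated ancient flow is a translator if its blow-down is a pair of planes with distinct angles meeting along a line. Yuan \cite{Yuan} recently showed that the connected embedded translators of this kind are the Joyce--Lee--Tsui examples.\footnote{For $m\geq4$, \cite{Yuan} assumes in addition that $|H|$ is uniformly continuous.}

Su and Wood \cite[Theorem 1.1]{SW} constructed exact translators invariant under any \emph{admissible} group $G\leq\SU(m-1)$. These are the compact connected groups whose moment map has a cohomogeneity-one Lagrangian in its zero level set. Their method is a separation of variables, generalising that of Castro--Lerma \cite{CL}. As they point out, it gives no new translators that are complete, smoothly embedded and almost-calibrated.

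In this paper, we construct such translators for every admissible $G$. We also remove the symmetry assumption from the existence theorem, replacing the orbit of $G$ by any special Legendrian link.\footnote{See Section \ref{sec-links} for links, their chords, and the necks $\mathcal N(\ell)$.} Instead of separating variables, we write the profile surface as a multi-valued graph. Throughout, $n:=m-1$.

\begin{ansatz}\label{ans}
Let $\Sigma\subset S^{2n-1}$ be a special Legendrian link and $\PP$ a complex polynomial of degree $k$. Define real functions $x$ and $p>0$ on $S:=\C$ by $x+i\log p=\PP$. They are local coordinates away from the critical points of $\PP$. Let $y,q:S\to\R$ be continuous functions of locally finite energy satisfying
\begin{equation}\label{eq-system}
y_x=q_p,\qquad q_x=-h(x+iy)\,(p^2+q^2)\,y_p,
\end{equation}
and put $u:=x+iy$ and $\zeta:=\log(p-iq)$. If $m=2$, take $h:=1$, $\kappa:=1$ and $z:=u$. If $m\geq3$, take a point $u_*\neq0$ outside the image of $u$, and
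\begin{equation}\label{eq-h}
h(u):=\Big(\frac{|u_*|}{|u-u_*|}\Big)^{2-2/n},\qquad \kappa:=n^n|u_*|^{n-1},\qquad z^n:=\kappa(u-u_*).
\end{equation}
Define $F:\Sigma\times S\to\C^n\times\C$ by $F(\sigma,\xi):=(z(\xi)\sigma,\zeta(\xi))$.
\end{ansatz}

\begin{theorem}\label{thm-main}
Let $m\geq2$ and $k\geq2$, and let $-\frac\pi2<\theta_1\leq\dots\leq\theta_k<\frac\pi2$ with $\theta_1<\theta_k$. For every $\Sigma$ and every $\PP$ of degree $k$, Ansatz \ref{ans} produces a smooth proper immersion $F:\Sigma\times\R^2\to\C^m$, with image $L$, such that:
\begin{itemize}
\item[a)] $F$ is an exact Lagrangian translator with bounded area ratios, and its Lagrangian angle takes values in $[\theta_1,\theta_k]$.
\item[b)] As $T\to\infty$, $L-Te_m$ converges smoothly on compact sets to the union of $k$ wings $\mathcal N(\ell_j)\times(\R-i\theta_j)$, where $\ell_j\subset\C$ is a line with direction $e^{i\theta_j}$.
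\item[c)] Suppose $\Sigma$ is embedded. Then $F$ is an embedding if $\Sigma$ has no chord in $(0,2\pi/n)$, or if $k=2$ and $\pi/n$ is the only such chord.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor-G}
For every admissible $G\leq\SU(m-1)$ and every $\varepsilon>0$, there is a complete, smooth, properly embedded, exact Lagrangian translator in $\C^m$ which is $G$-invariant with cohomogeneity two and has $0<\osc\theta<\varepsilon$.
\end{corollary}

\begin{example}
Let $m\geq3$. The groups $\SO(m-1)$ and $T^{m-2}$ give embedded translators diffeomorphic to $S^{m-2}\times\R^2$ and $T^{m-2}\times\R^2$, for every $k\geq2$. In the first case each wing is the product of a Lawlor neck and a line. The almost-calibrated translators of \cite{SW} are singular along a curve unless $G=\SO(m-1)$, in which case they are Joyce--Lee--Tsui translators.
\end{example}

\begin{example}
The higher genus links of Haskins--Kapouleas \cite{HK} are not orbits of any group. They give immersed almost-calibrated translators in $\C^4$.
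\end{example}

In $\C^2$, the Ansatz accounts for every simply connected example. We call a list $(\theta_1,\dots,\theta_k)$ \emph{unimodal} if, for each $c\in\R$, the indices with $\theta_j>c$ are consecutive modulo $k$. Monotone lists are unimodal, as are all lists with $k\leq3$.

\begin{theorem}\label{thm-class}
Let $L$ be a connected, properly immersed, almost-calibrated Lagrangian translator in $\C^2$ with bounded area ratios, normalised as in \eqref{eq-normal}.
\begin{itemize}
\item[a)] The map $\Phi:=\re z_1+i\log\re e^{z_2}:L\to\C$ is a proper branched cover of some finite degree $k$.
\item[b)] If $b_1(L)<\infty$, then $\Phi$ has finitely many branch points, and $\theta$ tends to a constant $\theta_j$ on each of the $k$ sheets as $\im\Phi\to\infty$. The cover and these angles determine $L$ up to translation in $\im z_1$.
\item[c)] If $L$ is simply connected and not a plane, it is given by Ansatz \ref{ans}, and the $\theta_j$ are not all equal.
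\end{itemize}
Conversely, every polynomial of degree $k$ and every non-constant list in $(-\frac\pi2,\frac\pi2)^k$ arise in this way from such a translator, possibly with branch points. It is smooth and embedded if the list is unimodal.
\end{theorem}

For $k=2$ the polynomial is $\xi^2$ up to translation and reparametrisation, and we recover the Joyce--Lee--Tsui translators. This case overlaps with \cite{Yuan}. For $k\geq3$ there is no such rigidity. Neves and Tian \cite[Section 1.1]{NT} asked whether two exact almost-calibrated translators that blow down to the same self-expander must differ by a rigid motion. The answer is no.

\begin{corollary}\label{cor-NT}
Let $k\geq3$, and let $\theta_1,\dots,\theta_k$ be as in Theorem \ref{thm-main}. There are uncountably many pairwise non-congruent, properly embedded, exact, almost-calibrated translators in $\C^2$ with the following properties. They are diffeomorphic to $\R^2$ and have bounded curvature and area ratios. Along any sequence of scales they have the same blow-down at every time. For $t\leq0$ it is the union of the planes $e^{i\theta_j}\R\times\R$, with multiplicity, and for $t>0$ it is a self-expander.
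\end{corollary}

We do not determine which covers occur in Theorem \ref{thm-class} b) when $L$ is not simply connected, since this involves a period problem. Nor do we characterise embeddedness beyond the sufficient conditions above.

Other constructions of Lagrangian translators include the moment map method of Konno \cite{Konno} and Su's gluing of grim reaper cylinders \cite{Su}. A representation formula in terms of the Gauss map is due to Lee \cite{Lee}.

\subsection*{Derivation of the Ansatz}
The reduction to a profile surface $(z,\zeta)$ is due to \cite{SW} when $\Sigma$ is an orbit. The use of a general link goes back to Joyce \cite{Joyce}, Haskins \cite{Haskins} and Castro--Li--Urbano \cite{CLU}. The system \eqref{eq-system} is modelled on Joyce's nonlinear Cauchy--Riemann equations for $\mathrm U(1)$-invariant special Lagrangians \cite{JoyceU1}.

The main observation is that for an almost-calibrated profile surface, the projection to the $(x,p)$ half-plane is a branched cover, and that this cover may be prescribed freely. In Section \ref{sec-existence} we solve \eqref{eq-system} on it, with estimates that do not depend on $u_*$. They show that $u$ omits a sector, and in Section \ref{sec-embedded} we place the singular point $u_*$ in this sector. Section \ref{sec-class} contains the classification.

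\section{Preliminaries}

We write $\omega_0$ and $\Omega_0$ for the standard K\"ahler form and holomorphic volume form of $\C^m$, and $e_m:=(0,\dots,0,1)$.

\subsection{Lagrangian Translators}
An oriented Lagrangian with angle $\theta$ has $H=J\nabla\theta$. It is therefore a \emph{translator}, meaning that $H=e_m^\perp$, exactly when $\theta+\im z_m$ is locally constant. It is \emph{almost-calibrated} if $\osc\theta<\pi$. After rotating $z_1$ and translating $z_m$, a connected almost-calibrated translator satisfies
\begin{equation}\label{eq-normal}
\theta=-\im z_m,\qquad \sup|\theta|<\pi/2.
\end{equation}
The first condition says that $e^{z_m}\Omega_0$ restricts to a positive real form.

We say $L$ has \emph{bounded area ratios} if $\vol(L\cap B_R)\leq CR^m$ for all balls $B_R$. Since $|H|\leq1$, the monotonicity formula shows that it suffices to check this for $R\geq1$. It also shows that unit balls centred on a properly immersed translator contain a definite amount of volume.

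\subsection{Special Legendrian Links}\label{sec-links}
A \emph{special Legendrian link} is a closed connected manifold $\Sigma$ immersed in $S^{2n-1}$, whose cone is special Lagrangian with angle $0$. For $n=1$ we take $\Sigma=\{1\}$. A \emph{chord} of $\Sigma$ is a number $\psi>0$ with $e^{i\psi}\Sigma\cap\Sigma\neq\emptyset$.

For a line $\ell\subset\C$, which must miss $0$ if $n\geq2$, put $\mathcal N(\ell):=\{z\sigma:z^n\in\ell,\ \sigma\in\Sigma\}$, using one continuous branch of $z$. This is an asymptotically conical special Lagrangian \cite{Haskins,Joyce}.

\begin{proposition}\label{prop-reduction}
Wherever $(u,\zeta)$ is an immersion, the map $F$ of Ansatz \ref{ans} is a Lagrangian translator with $\theta=\arctan(q/p)$ and volume form $\frac\kappa n|du\wedge d\zeta|\vol_\Sigma$. Conversely, a translator in $\C^2$ satisfying \eqref{eq-normal} solves \eqref{eq-system} with $h=1$ wherever $(x,p)$ are local coordinates.
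\end{proposition}

\begin{proof}
As $\Sigma$ is Legendrian, $\bar\sigma\cdot d\sigma=0$. So the induced metric is $|dz|^2+|d\zeta|^2+|z|^2g_\Sigma$, and $F^*\omega_0$ is the standard K\"ahler form in $(z,\zeta)$. By \eqref{eq-h}, $|dz|^2=h|du|^2$ and $z^{n-1}dz=\frac\kappa n du$. Writing $w:=e^\zeta=p-iq$, we get
\begin{align*}
F^*\omega_0&=h\,dx\wedge dy-|w|^{-2}dp\wedge dq=(hy_p+|w|^{-2}q_x)\,dx\wedge dp,\\
F^*(e^{z_m}\Omega_0)&=\pm\tfrac\kappa n\,du\wedge dw\wedge\vol_\Sigma,\\
du\wedge dw&=\big(1+y_xq_p-y_pq_x+i(y_x-q_p)\big)\,dx\wedge dp.
\end{align*}
Thus \eqref{eq-system} is equivalent to $F^*\omega_0=F^*\im(e^{z_m}\Omega_0)=0$. When it holds, $y_xq_p-y_pq_x\geq0$, so $F^*(e^{z_m}\Omega_0)$ is positive for a suitable orientation. The conclusions extend to critical points of $\PP$ by continuity.
\end{proof}

In the variables $\tau:=\log p$ and $v:=q/p=\tan\theta$, the system \eqref{eq-system} reads
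\begin{equation}\label{eq-tau}
y_x=v+v_\tau,\qquad h\,y_\tau=-\theta_x.
\end{equation}

\begin{lemma}\label{lem-admissible}
If $G$ is admissible, then some $G$-orbit $\Sigma$ is an embedded special Legendrian link, and all its chords are multiples of $\pi/n$.
\end{lemma}

\begin{proof}
There is an $(n-1)$-dimensional orbit in the zero level set of the moment map, and by scaling we may take it in $S^{2n-1}$. The vanishing of the moment map says that it is Legendrian. Since $G\leq\SU(n)$, its cone has constant angle modulo $\pi$, and multiplying by a unit scalar makes this angle $0$. If the orbits $e^{i\psi}\Sigma$ and $\Sigma$ meet, they coincide. Comparing angles then gives $n\psi\in\pi\mathbb Z$.
\end{proof}

\subsection{Elliptic Systems in the Plane}
Let $\HH:=\{(x,p):p>0\}$. On a branched cover of $\HH$, consider $H^1_{\rm loc}$ solutions of the linear system
\begin{equation}\label{eq-linear}
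y_x=q_p,\qquad q_x=-Ay_p,
\end{equation}
where $A$ is measurable and locally lies between positive constants. Then $(q_x/A)_x+q_{pp}=0$ and $y_{xx}+(Ay_p)_p=0$. These equations are locally uniformly elliptic and in divergence form. This remains true at a branch point, if we use a root of $x+ip-\text{const}$ as coordinate. So the maximum principle and the Caccioppoli and De Giorgi--Nash estimates apply \cite[Chapter 8]{GT}.

The pair $(x,p)$ also solves \eqref{eq-linear}. Hence, for every $a\in\R$, so does
\[ y^a:=y-ax,\qquad q^a:=q-ap.\]
The map $W^a:=y^a+iq^a$ has Jacobian $(y^a_x)^2+A(y^a_p)^2$, so it is locally quasiregular. We use the following representation theorem \cite[Part II, Chapter 6]{BJS}.

\begin{theorem}[Bers--Nirenberg]\label{thm-BN}
Let $D$ be bi-Lipschitz to the closed unit disc $\overline{\mathbb D}$. Let $\Psi:D\to\C$ be continuous and in $H^1$, with
\begin{equation}\label{eq-BN}
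|D\Psi|^2\leq K\Jac\Psi+C|\Psi|^2\quad\text{a.e.}
\end{equation}
Then $\Psi=e^{\varrho}\cdot(g\circ\chi)$, where $\chi:D\to\overline{\mathbb D}$ is an orientation-preserving homeomorphism, $g$ is continuous on $\overline{\mathbb D}$ and holomorphic in $\mathbb D$, and $\varrho$ is continuous on $D$ and real on $\partial D$. If $C=0$, one may take $\varrho=0$.
\end{theorem}

In particular, suppose that $\Psi\not\equiv0$ satisfies \eqref{eq-BN} locally on a connected surface. Then its zeros are isolated and have positive local degree. So they persist, with multiplicity, under locally uniform approximation of $\Psi$.

\begin{lemma}\label{lem-smooth}
Let $h$ be smooth and positive, and let $(y,q)$ solve \eqref{eq-system}. Then $x,y,p,q$ are smooth in isothermal coordinates for $A\,dx^2+dp^2$, where $A=h(p^2+q^2)$. If some $W^a$ has local degree one at a point, then $(u,\zeta)$ is an immersion there.
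\end{lemma}

\begin{proof}
Isothermal coordinates $\xi$ exist by the measurable Riemann mapping theorem. In them, $dp=\sqrt A\,{*dx}$ and $dq=\sqrt A\,{*dy}$. So $x$ and $y$ solve $d(\sqrt A\,{*d}\,\cdot)=0$, and all four functions are H\"older continuous. Since $A$ is a smooth function of them, Schauder estimates give smoothness.

By Hartman--Wintner \cite{HW}, a non-constant $y^a$ has an expansion $\text{const}+\re(\alpha\xi^l)+o(|\xi|^l)$, with $\alpha\neq0$, which may be differentiated once. Then $q^a=\text{const}+\sqrt{A(0)}\im(\alpha\xi^l)+o(|\xi|^l)$. So $W^a$ has local degree $l$, and $dW^a$ is invertible if $l=1$.
\end{proof}

We always give $S$ the smooth structure defined by these coordinates.

\section{Solutions on Branched Covers}\label{sec-existence}

\subsection{Sheets and Sectors}
Fix $\PP$ of degree $k\geq2$, and real numbers $a_1,\dots,a_k$, not all equal, indexed modulo $k$. Put $\Lambda:=\max|a_j|$ and $\pi:=(x,p):S\to\HH$. Let $K_b:=[-b,b]\times[1/b,b]$. Fix $r>1$ so that all branch values of $\pi$ lie in the interior of $K_r$, and put $Y:=[-r,r]\times[1/r,\infty)$.

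The complements in $\HH$ of $[-r,r]\times(0,r]$ and of $Y$ are simply connected and contain no branch values. So each has $k$ disjoint lifts, which we call the \emph{sheets} $E_j$ and the \emph{sectors} $V_j$ respectively. For $b\geq r$ the set $\pi^{-1}(K_b)$ is a disc, so the monodromy around $K_r$ is a $k$-cycle. We number the lifts so that $V_j$ agrees with $E_j$ over $\{x<-r\}$ and with $E_{j+1}$ over $\{x>r\}$.

A \emph{weight} is a smooth bounded function $h$ on $\C$ such that
\[h(u)\geq(1+|u|)^{-\gamma},\qquad\gamma:=2-2/n\in[0,2).\]

\begin{proposition}\label{prop-existence}
For every weight $h$, the system \eqref{eq-system} has a solution on $S$ with the following properties. The constants $C$ and $P_0$ do not depend on $h$.
\begin{itemize}
\item[a)] $\min a_j\leq q/p\leq\max a_j$.
\item[b)] There are $b_j\in\R$ such that, on $E_j\cap\{p\geq P_0\}$,
\[|q-a_jp|\leq C,\qquad|y-a_jx-b_j|\leq C(1+|x|)/p.\]
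\item[c)] $|y|\leq C$ on $\pi^{-1}(Y)$. On $V_j$,
\begin{align*}
y&\geq\max(a_jx,a_{j+1}x)-C\quad\text{if }a_j\leq a_{j+1},\\
y&\leq\min(a_jx,a_{j+1}x)+C\quad\text{if }a_j\geq a_{j+1}.
\end{align*}
\item[d)] Each $W^a$ takes each real value at most $k$ times, counted with multiplicity, and at most once if $(a_j)$ is unimodal.
\end{itemize}
\end{proposition}

To prove this, we first solve a Dirichlet problem.

\subsection{The Approximate Problem}
Fix any $d\in\R$. For large $N$, let $S_N$ be the preimage of $[d-N,d+N]\times(0,N]$, completed by adding $k$ bottom edges over $\{p=0\}$. It is a closed Lipschitz disc. Its boundary consists of the bottom edges and one arc in each sheet, and these arcs occur in the cyclic order $1,\dots,k$.

\begin{lemma}\label{lem-approx}
There is a solution $(y,q)$ of \eqref{eq-linear} on $S_N$ with
\[A=\big(h(x+iy)+N^{-1}\big)\big(p^2+q^2+N^{-1}\big),\]
such that $q=a_jp$ on $E_j\cap\partial S_N$, $q=0$ on the bottom edges, and $y$ has mean zero on $\pi^{-1}(K_r)$. It is continuous on $S_N$. Away from the branch points, it is smooth in the interior and $C^1$ up to the boundary. Moreover,
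\begin{equation}\label{eq-qbounds}
p\min a_j\leq q\leq p\max a_j,\qquad|q-a_jp|\leq2\Lambda r\ \text{ on }E_j\cap\{p\geq r\}.
\end{equation}
\end{lemma}

\begin{proof}
Given $(\hat y,\hat q)\in L^2\times L^2$ with $|\hat q|\leq\Lambda p$, define $A$ using $(\hat y,\hat q)$. It lies between positive constants that do not depend on $(\hat y,\hat q)$. Let $q\in H^1$ solve $(q_x/A)_x+q_{pp}=0$ with the given Lipschitz boundary values. The form $q_p\,dx-A^{-1}q_x\,dp$ is closed on the disc $S_N$, so it equals $dy$ for a unique normalised $y\in H^1$. The maximum principle for the functions $q^a$ gives the first inequality in \eqref{eq-qbounds}, and then the second.

The map $(\hat y,\hat q)\mapsto(y,q)$ has image bounded in $H^1$, hence precompact in $L^2$. It is continuous, because bounded a.e.\ convergence of the coefficients gives weak $H^1$ convergence of the solutions. Schauder's theorem provides a fixed point.

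Near each boundary point, some $q^a$ vanishes on $\partial S_N$. Reflect $q^a$ oddly, and $y^a$ and $A$ evenly, in the edges through that point. This gives an interior solution of \eqref{eq-linear}. So $y$ and $q$ are H\"older continuous on $S_N$, and hence so is the reflected coefficient. The remaining claims follow from Schauder estimates.
\end{proof}

\subsection{Uniform Estimates}
In this subsection $(y,q)$ is the solution of Lemma \ref{lem-approx}. Constants are independent of $h$, $d$ and $N$, and each statement holds for all sufficiently large $N$. The only property of $A$ that we use quantitatively is $A\geq(1+|u|)^{-\gamma}p^2$. We begin with a form of the classical length--area principle.

\begin{lemma}\label{lem-lengtharea}
Let $B$ be a rectangle and $B'$ an open rectangle containing the enlargement of $B$ by $\rho$ horizontally and $\delta$ vertically, up to its boundary. Let $D$ be a union of components of the part of $S_N$ over $B'$. Suppose that $D$ meets $\partial S_N$ at most in a top edge on which $q^a=0$. Let $I$ be an interval of values taken by $y^a$ at points of $D\setminus\partial S_N$ over $B$. If $A\geq A_0$ on $D\cap\{y^a\in I\}$, then
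\[|I|\min(\delta^2,A_0\rho^2)\leq\area(D)\,\osc_Dq^a,\]
where area is measured by $dx\,dp$.
\end{lemma}

\begin{proof}
Almost every $c\in I$ is a regular value of $y^a$ that is not taken at a branch point. Take a component of $\{y^a=c\}$ in the interior of $D$ through a point over $B$, and parametrise it by $(\dot x,\dot p)=(-y^a_p,y^a_x)$. By \eqref{eq-linear},
\[\dot q^a=A\dot x^2+\dot p^2>0.\]
So the curve is not closed, and it cannot tend to the top edge in both directions. Its projection therefore approaches $\partial B'$. If $T(c)$ is its total parameter length, the Cauchy--Schwarz inequality gives $\min(\delta^2,A_0\rho^2)\leq T(c)\osc_Dq^a$. By the coarea formula, $\int_IT(c)\,dc\leq\area(D)$.
\end{proof}

\begin{lemma}\label{lem-ybounds}
For each $b\geq r$ we have $|y|\leq C(b)$ on $\pi^{-1}(K_b)$. There are constants $C_1,M_0,P_0$ such that, for $M\geq M_0$ and $P\geq P_0$, the oscillation of $y-a_jx$ on $E_j\cap\{|x|\leq M,\ p\geq P\}$ is at most $2C_1M/P$. In particular, $|y|\leq C$ on $\pi^{-1}(Y)$.
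\end{lemma}

\begin{proof}
The set $\pi^{-1}(K_b)$ is connected and contains a zero of $y$. Suppose that $|y|$ reaches a value $M\geq b+1$ on it. Apply Lemma \ref{lem-lengtharea} with $a=0$, $I=\pm[0,M]$, $B=K_b$, $\rho=M^{\gamma/2}$ and $\delta=1/(2b)$, taking $D$ to be the full preimage of $B'=(-b-\rho,b+\rho)\times(1/(2b),2b)$. Where $y\in I$ we have $1+|u|\leq3M$, so $A\geq M^{-\gamma}/(36b^2)$. Also $\osc_Dq\leq4\Lambda b$. Hence
\[M\leq576\,k\Lambda b^4\,(b+M^{\gamma/2}).\]
Since $\gamma<2$, this fails for some $M=C(b)$, which proves the first claim.

Next let $a=a_j$, $M\geq1$ and $P\geq2r$. Take $B=[-M,M]\times[P,2P]$, and let $D$ be the part of $E_j$ over $B'=(-2M,2M)\times(P/2,4P)$. Then $\rho=M$, $\delta=P/2$, $\area(D)\leq14MP$ and $\osc_Dq^a\leq4\Lambda r$. Where $|y^a|\leq M$ we have $1+|u|\leq(4+2\Lambda)M$, so $A\geq P^2/(4(4+2\Lambda)^2M^2)$. Lemma \ref{lem-lengtharea} gives a constant $C_1=C_1(\Lambda,r)$ such that
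\begin{equation}\label{eq-dyadic}
|I|\leq C_1M/P\quad\text{for every interval }I\subset[-M,M]\text{ of values of }y^a\text{ on }B.
\end{equation}
Let $P_0:=\max(2r,8C_1)$. By the first claim we can choose $M_0\geq r$ so that $|y^a|\leq M_0/2$ at the point of $E_j$ over $(0,P_0)$. For $M\geq M_0$, apply \eqref{eq-dyadic} successively with $P=2^lP_0$, $l=0,1,\dots$. The boxes are connected and consecutive ones meet. By induction,
\[|y^a|\leq\frac M2+\sum_l\frac{C_1M}{2^lP_0}\leq\frac{3M}4\]
on all of them. So \eqref{eq-dyadic} bounds the whole oscillation of $y^a$ on $B$ for every $P\geq P_0$. Summing over dyadic boxes gives the second claim, and the third follows from the first two.
\end{proof}

\begin{lemma}\label{lem-wedge}
The inequalities of Proposition \ref{prop-existence} c) hold on $S_N$.
\end{lemma}

\begin{proof}
Suppose $a_j\leq a\leq a_{j+1}$. By Lemma \ref{lem-ybounds} we may choose $C$ so that $\eta:=\max(-C-y^a,0)$ vanishes on $\pi^{-1}(Y)$. Orient $\partial S_N$ anticlockwise. On the right edge of $V_j$ we have $q^a=(a_{j+1}-a)p$ with $p$ increasing. On the left edge we have $q^a=(a_j-a)p$ with $p$ decreasing. Along horizontal edges $q^a$ is constant. Hence, by Stokes' theorem,
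\[0\leq\int_{\partial(V_j\cap S_N)}\eta\,dq^a=\int_{V_j\cap S_N}d\eta\wedge dq^a=-\int_{V_j\cap S_N}(\eta_x^2+A\eta_p^2)\,dx\,dp.\]
So $\eta=0$, that is, $y\geq ax-C$ on $V_j$. Now take $a=a_j$ and $a=a_{j+1}$. The case $a_j\geq a_{j+1}$ is the same with signs reversed.
\end{proof}

The last estimate is in the spirit of the Rad\'o--Kneser--Choquet theorem.

\begin{lemma}\label{lem-valence}
Proposition \ref{prop-existence} d) holds in the interior of $S_N$.
\end{lemma}

\begin{proof}
On $\partial S_N$, the function $q^a$ vanishes on the bottom edges and equals $(a_j-a)p$ in $E_j$. So we can divide $\partial S_N$ into $2\mu$ arcs on which $q^a$ is alternately $\geq0$ and $\leq0$. We can always take $\mu=k$, and we can take $\mu=1$ in the unimodal case.

Write $W^a=g\circ\chi$ as in Theorem \ref{thm-BN}. The function $g$ is non-constant, because the $a_j$ are not all equal. Let $e^{it_1},\dots,e^{it_{2\mu}}$ be the images of the division points. Choose a polynomial $g_0$ with $\im g_0(e^{it})=\pm\prod_l\sin\frac{t-t_l}2$, where the sign matches that of $\im g$ on the arcs. For $\varepsilon>0$, the function $g+\varepsilon g_0$ is real at only $2\mu$ points of the circle. So its boundary curve winds at most $\mu$ times around any real point not on that curve. If $g$ took a real value more than $\mu$ times, then for small $\varepsilon$ the function $g+\varepsilon g_0$ would take all nearby values more than $\mu$ times. This contradicts the argument principle.
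\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-existence}]
By \eqref{eq-qbounds} and Lemma \ref{lem-ybounds}, the approximate solutions are uniformly bounded on compact subsets of $S$. Their coefficients therefore lie between positive constants on each compact set. By the Caccioppoli and De Giorgi--Nash estimates, a subsequence converges locally uniformly and weakly in $H^1_{\rm loc}$. The coefficients converge locally uniformly, so the limit solves \eqref{eq-system}.

Parts a)--c) follow from \eqref{eq-qbounds} and Lemmas \ref{lem-ybounds} and \ref{lem-wedge}. By b), no $W^a$ is constant. So d) follows from Lemma \ref{lem-valence} and the persistence of zeros.
\end{proof}

\section{Embedded Translators in $\C^m$}\label{sec-embedded}

\subsection{The Profile Surface}

\begin{proposition}\label{prop-profile}
For the solution of Proposition \ref{prop-existence}, the map $(u,\zeta):S\to\C^2$ is smooth and proper. It is an immersion away from the branch points of $\pi$, and an embedding if $(a_j)$ is unimodal. If $U\subset S$ is a Borel set with $\operatorname{diam}u(U)\leq\Delta$ and $\osc_U\re\zeta\leq R$, where $R\geq1$, then
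\begin{equation}\label{eq-area}
\int_U|du\wedge d\zeta|\leq C\Delta R.
\end{equation}
\end{proposition}

\begin{proof}
Smoothness is Lemma \ref{lem-smooth}. Away from the branch points the surface is locally a graph over $(x,p)$. The map $(x,\tau)$ is proper and $\re\zeta-\tau=-\log\cos\theta$ is bounded, so $(u,\zeta)$ is proper.

Put $s:=y-vx$. The points where $(v,s)=(a,c)$ are exactly those where $W^a=c$. So by Proposition \ref{prop-existence} d), the map $(v,s)$ is at most $k$-to-one. In the unimodal case it is injective, and hence so is $(u,\zeta)$. Moreover, $W^{v(\xi)}$ then has local degree one at each $\xi$, so $(u,\zeta)$ is an immersion by Lemma \ref{lem-smooth}.

From \eqref{eq-tau} and the proof of Proposition \ref{prop-reduction},
\begin{align}
|du\wedge d\zeta|&=\cos\theta\,\big(1+y_x^2+h(1+v^2)y_\tau^2\big)\,dx\,d\tau,\label{eq-density}\\
ds\wedge dv&=\big((y_x-v)^2+h(1+v^2)y_\tau^2\big)\,dx\wedge d\tau.\nonumber
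\end{align}
Hence $|du\wedge d\zeta|\leq(1+2\Lambda^2)|dx\wedge d\tau|+2|ds\wedge dv|$. Both $(x,\tau)$ and $(v,s)$ are at most $k$-to-one. The image of $U$ under the first has area at most $C\Delta R$. Under the second it has area at most $2\Lambda(1+\Lambda)\Delta$, since $|v|\leq\Lambda$. This proves \eqref{eq-area}.
\end{proof}

\subsection{Avoiding the Singular Point}\label{sec-avoid}
Let $a_j:=\tan\theta_j$, with $\theta_j$ as in Theorem \ref{thm-main}. If $m=2$ we use the weight $h=1$, so suppose that $m\geq3$. Let $l$ be such that $a_1=\dots=a_l<a_{l+1}$.

By Proposition \ref{prop-existence} c), over $\{x>r\}$ we have $y\leq a_1x+C$ on $V_k,V_1,\dots,V_{l-1}$, and $y\geq a_{l+1}x-C$ on $V_l,\dots,V_{k-1}$. So, \emph{for every weight}, $u$ omits the open set
\[\Gamma:=\{x>r,\ a_1x+C<y<a_{l+1}x-C\}.\]
Put $a:=(a_1+a_{l+1})/2$ and $u_*:=d(1+ia)$. There is $\varepsilon\in(0,1)$ such that, for all large $d$, the set $\Gamma$ contains the disc $\{|u-u_*|\leq\varepsilon d\}$ and the ray $\{tu_*:t\geq1\}$. Fix such a $d\geq1$.

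Define $h$ by \eqref{eq-h} outside the disc. Extend it smoothly over the disc as a function of $|u-u_*|$ which is at least $1$. Since $|u-u_*|\leq|u_*|(1+|u|)$, this $h$ is a weight. Take the solution of Proposition \ref{prop-existence} for this weight, using the same $d$ in the definition of $S_N$. It omits the disc, so it solves \eqref{eq-system} with the unmodified function \eqref{eq-h}. It omits the ray, so $z$ has a branch whose argument lies in an open interval of length $2\pi/n$.

\subsection{Links with a Chord of Length $\pi/n$}
The following lemma is needed only for the second case of Theorem \ref{thm-main} c).

\begin{lemma}\label{lem-antipodal}
Let $m\geq3$ and $k=2$. If $d$ is large, there are no $\xi,\xi'\in S$ with $\zeta(\xi)=\zeta(\xi')$ and $u(\xi)+u(\xi')=2u_*$.
\end{lemma}

\begin{proof}
Let $\beta:=(a_2-a_1)/2$. For the limit and for the approximate solutions, we have
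\begin{equation}\label{eq-threeparts}
y^a\geq\beta|x|-C\text{ on }V_1,\quad y^a\leq-\beta|x|+C\text{ on }V_2,\quad|y^a|\leq C\text{ on }\pi^{-1}(Y),
\end{equation}
with $C$ independent of $d$. Take $d>r$ so large that $\beta(2d-r)>2C$. A pair $\xi,\xi'$ as in the statement has $x(\xi)+x(\xi')=2d$ and $y^a(\xi)+y^a(\xi')=0$. By \eqref{eq-threeparts}, one point must lie in $V_1$ and the other in $V_2$.

Regard each sector as a copy of $\HH\setminus Y$. Let $Y':=Y+(2d,0)$, and on $\HH\setminus Y'$ define
\[\tilde y(x,p):=2ad-y|_{V_2}(2d-x,p),\qquad\tilde q(x,p):=q|_{V_2}(2d-x,p).\]
As $h$ is symmetric about $u_*$, this pair solves the same system as $(y,q)$. We must show that
\[\Psi:=(y|_{V_1}-\tilde y)+i(q|_{V_1}-\tilde q)\]
has no zero in $\HH\setminus(Y\cup Y')$.

Define $\Psi_N$ in the same way from the approximate solutions. Its domain is the polygon $D_N$, the closure of $([d-N,d+N]\times[0,N])\setminus(Y\cup Y')$. The two coefficients $A$ differ by $O(|\Psi_N|)$, and $\tilde y_p$ is bounded on $D_N$. So $\Psi_N$ solves \eqref{eq-linear} up to an error $O(|\Psi_N|)$, and hence satisfies \eqref{eq-BN}. On $\partial D_N$ we have:
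\begin{itemize}
\item $\re\Psi_N<0$ along $\partial Y$ and $\re\Psi_N>0$ along $\partial Y'$, by \eqref{eq-threeparts};
\item $\im\Psi_N=(a_2-a_1)N>0$ on the top edge between $Y$ and $Y'$;
\item $\im\Psi_N=0$ on all other edges.
\end{itemize}
So $\Psi_N(\partial D_N)$ misses the open negative imaginary axis. In Theorem \ref{thm-BN} the factor $e^\varrho$ is positive on the boundary, so $g(\partial\mathbb D)$ also misses this ray. By the argument principle, $g$ omits the ray in $\mathbb D$. As $g$ is non-constant and hence open, it omits $0$ as well. Thus $\Psi_N$ has no interior zeros.

The limit $\Psi$ satisfies \eqref{eq-BN} locally, and is not identically zero by \eqref{eq-threeparts}. A zero of $\Psi$ would therefore persist to $\Psi_N$, so there is none.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{thm-main}]
Take the solution from Section \ref{sec-avoid}. The list $(a_j)$ is monotone, so $(u,\zeta)$ is a proper embedding by Proposition \ref{prop-profile}. By Proposition \ref{prop-reduction}, $F$ is a proper immersion and a translator, with $\theta_1\leq\theta\leq\theta_k$. The Liouville form pulls back to a closed form on the disc $S$, so $F$ is exact.

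For the area ratios, consider a ball $B_R(z_0)\subset\C^n$ with $R\geq1$. We claim that the pairs $(z,\sigma)$ with $z\sigma\in B_R(z_0)$ are covered by a bounded number of products $Z\times\Sigma'$ satisfying
\[\operatorname{diam}\{z^n:z\in Z\}\cdot\vol(\Sigma')\leq CR^n.\]
If $|z_0|\leq4R$, take $Z=\{|z|\leq5R\}$ and $\Sigma'=\Sigma$. Otherwise, use that $(e^{i\psi},\sigma)\mapsto e^{i\psi}\sigma$ is an immersion of the compact manifold $S^1\times\Sigma$. This gives a cover by boundedly many products with $\operatorname{diam}Z\leq CR$ and with $\Sigma'$ a ball of radius $CR/|z_0|$, and the claim follows. Together with \eqref{eq-area}, it bounds the volume of $L$ in any ball of radius $R$ by $CR^{n+1}$. This proves a).

For large $T$, the part of $L-Te_m$ in a given compact set comes from the $k$ sheets. On $E_j$, Proposition \ref{prop-existence} b) shows that $(y,v)\to(a_jx+b_j,a_j)$ as $\tau\to\infty$, locally uniformly in $x$. The system \eqref{eq-tau} is elliptic and invariant under translation in $\tau$, so the convergence is smooth. If $m\geq3$, the limiting lines miss $\Gamma$, and hence miss $u_*$ and the branch cut. This proves b).

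Finally, suppose $F(\sigma,\xi)=F(\sigma',\xi')$. Then $\zeta(\xi)=\zeta(\xi')$. If $m=2$, this and $u(\xi)=u(\xi')$ give $\xi=\xi'$. If $m\geq3$, then $z(\xi')=e^{\pm i\psi}z(\xi)$, where $\psi\in[0,2\pi/n)$ is zero or a chord. The value $\psi=\pi/n$ means that $u(\xi)+u(\xi')=2u_*$, which Lemma \ref{lem-antipodal} excludes when $k=2$. So in both cases of c) we have $\psi=0$, and then $\xi=\xi'$ and $\sigma=\sigma'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-G}]
Apply Theorem \ref{thm-main} to the orbit $\Sigma$ of Lemma \ref{lem-admissible}, with $k=2$ and $0<\theta_2-\theta_1<\varepsilon$.
\end{proof}

\section{Classification of Translators in $\C^2$}\label{sec-class}

From now on $m=2$ and $h=1$. Eliminating $y$ from \eqref{eq-tau} gives
\begin{equation}\label{eq-scalar}
v_{\tau\tau}+v_\tau+(\arctan v)_{xx}=0.
\end{equation}
For bounded $v$ this is uniformly elliptic. So all derivatives of $v$ are bounded outside a unit neighbourhood of the branch values.

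\subsection{The Branched Cover}

\begin{proposition}\label{prop-cover}
In the setting of Theorem \ref{thm-class}, $\Phi=x+i\tau$ is a proper branched cover of finite degree $k$. It has at most $k-1+b_1(L)$ branch points.
\end{proposition}

\begin{proof}
Write $u=z_1$, $\zeta=z_2$ and $w=e^\zeta=p-iq$. In an oriented orthonormal frame of $L$, the matrix with rows $du$ and $d\zeta$ is unitary with determinant $e^{i\theta}$. Hence $d\zeta=e^{i\theta}{*d\bar u}$, and so
\begin{equation}\label{eq-star}
dp=|w|\,{*dx},\qquad dq=|w|\,{*dy},\qquad|\nabla x|^2+|\nabla y|^2=1.
\end{equation}
Thus $d\tau={*dx}/\cos\theta$, and $\Phi$ is quasiregular with Jacobian $|\nabla x|^2/\cos\theta$. If $\Phi$ were constant, $L$ would cover the product of a line and a grim reaper, which is not almost-calibrated. So $L$ has a complex structure in which $\Phi$ is holomorphic and non-constant. Passing to it changes Dirichlet integrals by a bounded factor.

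By quadratic area growth, for any compact $D\subset L$ and all large $R$, there is a logarithmic cut-off $\chi_R$ which equals $1$ on $D$, is supported in $B_R(0)$, and has energy at most $C_2/\log R$. The constant $C_2$ is independent of $D$.

\emph{Finite valence.} Let $D$ be a smooth compact domain containing $\nu$ preimages of a point $\Phi_0$, none on $\partial D$. Choose a smooth compact domain $D_R$ with $L\cap B_R\subset D_R\subset L\cap B_{2R}$, with no preimage on $\partial D_R$. We may assume that both boundaries avoid the critical points of $\Phi$. Let $\chi$ equal $1$ on $D$, be harmonic in $D_R\setminus D$, and vanish on $\partial D_R$. Its energy $c_R$ is at most $C_2/\log R$, and equals its flux through each of the two boundaries. Green's formula for $U:=\log|\Phi-\Phi_0|$ gives
\[2\pi\nu\leq\int\chi\,\Delta U\leq c_R\Big(\max_{\partial D_R}U-\min_{\partial D}U\Big)\leq\frac{C_2}{\log R}\big(\log R+C(D,\Phi_0)\big).\]
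Letting $R\to\infty$ shows that $\nu\leq C_2/2\pi$.

\emph{Properness.} Let $K\subset\C$ be compact, and let $\eta\in C_c^\infty(\C)$ equal $1$ on $K$. By finite valence and the formula for the Jacobian, $|\nabla x|^2$ is integrable on $\Phi^{-1}(\operatorname{supp}\eta)$. On this set $q$, $|w|$ and $|w|^{-1}$ are bounded. By \eqref{eq-star}, $d(|w|^{-1}{*dq})=0$. Caccioppoli's inequality with $\phi:=(\eta\circ\Phi)\chi_R$ gives
\[\int\phi^2|w|\,|\nabla y|^2\leq4\int\frac{q^2}{|w|}|\nabla\phi|^2\leq C\int_{\Phi^{-1}(\operatorname{supp}\eta)}|\nabla x|^2+\frac C{\log R}.\]
So $|\nabla y|^2$ is integrable on $\Phi^{-1}(K)$, and by \eqref{eq-star} this set has finite area. This holds for every $K$. Now $\Phi$ is Lipschitz as a function on the slab containing $L$, and unit balls centred on $L$ contain a definite amount of area. So each $\Phi^{-1}(K)$ is bounded in $\C^2$, and hence compact.

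\emph{Branch points.} Let $\Delta$ be a large disc whose boundary avoids the branch values. Then $\Phi^{-1}(\Delta)$ is connected. Its complement has no compact component, by the maximum principle, so $b_1(\Phi^{-1}(\Delta))\leq b_1(L)$. The bound follows from the Riemann--Hurwitz formula.
\end{proof}

\subsection{Asymptotics of the Wings}
The next proof uses the method of doubling variables, as in \cite{AC}.

\begin{lemma}\label{lem-wing}
If $v$ is a smooth bounded solution of \eqref{eq-scalar} on $\{\tau\geq\tau_0\}$, then $|v-a|\leq Ce^{-\tau}$ for some $a\in\R$.
\end{lemma}

\begin{proof}
Let $|v|\leq\Lambda$. Write \eqref{eq-scalar} as $v_{\tau\tau}+v_\tau+c(v)v_{xx}+c'(v)v_x^2=0$, where $c(v)=(1+v^2)^{-1}\in[c_0,1]$ and $|c'|\leq1$. For $\varepsilon,\delta>0$, put $\phi(t):=\frac{c_0}2\log(1+\varepsilon t)$, so that $c_0\phi''=-2\phi'^2$. On $\{x\geq\tilde x,\ \tau\geq\tau_0\}$, consider
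\[Z:=v(x,\tau)-v(\tilde x,\tau)-\phi(x-\tilde x)-2\Lambda e^{\tau_0-\tau}-\delta\big(\sqrt{1+x^2}+\tau-\tau_0\big).\]
It is negative on the boundary and tends to $-\infty$ at infinity. Suppose it has a positive maximum. At that point $\phi\leq2\Lambda$, so $\phi'$ is bounded below by a positive constant independent of $\delta$. The derivative tests give
\[v_x(x)=\phi'+O(\delta),\quad v_x(\tilde x)=\phi',\quad v_{xx}(x)\leq\phi''+\delta,\quad-v_{xx}(\tilde x)\leq\phi'',\]
and $(\partial_\tau^2+\partial_\tau)(v(x,\tau)-v(\tilde x,\tau))\leq\delta$. Subtracting the equations at $x$ and $\tilde x$, we obtain
\[0\leq2c_0\phi''+2\phi'^2+O(\delta)=-2\phi'^2+O(\delta).\]
This is false for small $\delta$, so $Z\leq0$. Let $\delta\to0$ and then $\varepsilon\to0$, and apply the same argument to $-v$. We find that $\osc_xv(\cdot,\tau)\leq2\Lambda e^{\tau_0-\tau}$.

Now take $\eta\in C_c^\infty(\R)$ with $\eta\geq0$ and $\int\eta=1$, and put $v_R(\tau):=R^{-1}\int v\,\eta(x/R)\,dx$. Integrating \eqref{eq-scalar} by parts gives $v_R''+v_R'=O(R^{-2})$. So along a sequence $R\to\infty$, $v_R$ converges to a function $a+be^{-\tau}$. By the oscillation bound, $|v-a-be^{-\tau}|\leq2\Lambda e^{\tau_0-\tau}$.
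\end{proof}

\subsection{Uniqueness}
We use the $L^1$ contraction method for nonlinear diffusion equations. If $v$ and $\tilde v$ solve \eqref{eq-scalar}, then $v-\tilde v$ and $\theta-\tilde\theta$ have the same sign. Kato's inequality therefore gives, in the sense of distributions,
\begin{equation}\label{eq-kato}
|v-\tilde v|_{\tau\tau}+|v-\tilde v|_\tau+|\theta-\tilde\theta|_{xx}\geq0.
\end{equation}
Note also that $|\theta-\tilde\theta|\leq|v-\tilde v|$.

\begin{lemma}\label{lem-L1}
Let $\mathcal D$ and $\mathcal E$ be continuous on $\R^2$, with $0\leq\mathcal E\leq\mathcal D\leq C\min(1,e^{-\tau})$. Suppose that $\mathcal D_{\tau\tau}+\mathcal D_\tau+\mathcal E_{xx}\geq-f$ in the sense of distributions, where $f\geq0$ is bounded and compactly supported. Then $\int\mathcal D(x,\tau)\,dx\leq\|f\|_{L^1}$ for all $\tau$.
\end{lemma}

\begin{proof}
For $R>2$ let $\eta:=1/\cosh(x/R)$, so that $\eta''\leq\eta/R^2$. Put $\alpha:=(1/4-R^{-2})^{1/2}$ and $J(\tau):=e^{\tau/2}\int\mathcal D\eta\,dx$. Then $J''-\alpha^2J\geq-e^{\tau/2}\int f\,dx$, and $J\to0$ as $\tau\to\pm\infty$. By the maximum principle,
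\[J(\tau)\leq\frac1{2\alpha}\iint e^{-\alpha|\tau-t|+t/2}f(x,t)\,dx\,dt.\]
Multiply by $e^{-\tau/2}$ and let $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-class}]
Part a) and the finiteness of the branch set are Proposition \ref{prop-cover}. By Proposition \ref{prop-reduction}, $v$ is a bounded solution of \eqref{eq-scalar}. Lemma \ref{lem-wing} gives the limits on the sheets.

Suppose that two translators, possibly branched, have the same cover and the same limits. Let $\mathcal D$ and $\mathcal E$ be the sums of $|v-\tilde v|$ and $|\theta-\tilde\theta|$ over the fibres of $\Phi$. By Lemma \ref{lem-wing}, $\mathcal D\leq C\min(1,e^{-\tau})$. By \eqref{eq-kato}, $\mathcal D_{\tau\tau}+\mathcal D_\tau+\mathcal E_{xx}\geq0$ away from the branch values. This inequality extends across them, because $\mathcal D,\mathcal E\in H^1_{\rm loc}$ and points have zero capacity. Lemma \ref{lem-L1} with $f=0$ gives $v=\tilde v$. By \eqref{eq-tau}, $y-\tilde y$ is then constant. This proves b).

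If $L$ is simply connected, it is conformally $\C$, since the disc admits no proper holomorphic map to $\C$. So $\Phi$ is a polynomial. If all the $\theta_j$ are equal, then the constant function solves \eqref{eq-scalar} with the same limits. The argument above shows that $v$ is constant, and by \eqref{eq-tau} $L$ is a plane. This proves c).

The converse follows from Propositions \ref{prop-reduction}, \ref{prop-existence} and \ref{prop-profile}, with $h=1$ and $a_j=\tan\theta_j$.
\end{proof}

\subsection{Translators with the Same Blow-Down}
The blow-downs of $L$ are the limits of $L^\lambda_t:=\lambda(L+t\lambda^{-2}e_2)$ along sequences $\lambda\to0$. We recall \cite[Theorem 3.1]{NT}. Let $L\subset\C^2$ be an exact almost-calibrated translator with bounded area ratios. Along a subsequence, $L^\lambda_t$ converges as a Radon measure to one fixed union of planes for all $t\leq0$, and to the flow of a self-expander for $t>0$.

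\begin{proof}[Proof of Corollary \ref{cor-NT}]
For $c>0$, let $L_c$ be the translator of Theorem \ref{thm-main} with $m=2$ and $\PP=\xi^k-c\xi$. Outside a compact set, all derivatives of $v$ and of $\nabla y$ are bounded, so $L_c$ has bounded curvature. By Proposition \ref{prop-existence} b) and interior estimates, its blow-down for $t<0$ is the union of the planes $e^{i\theta_j}\R\times\R$. By \cite{NT}, the same is true at $t=0$.

\emph{The blow-downs agree.} Take two of these translators, and choose $r$ to suit both. Outside $K_r$ their covers are isomorphic, by a map that matches the sheets $E_j$. Write $\delta v$ and $\delta y$ for the differences of the solutions. Sum $|v-\tilde v|$ and $|\theta-\tilde\theta|$ over the fibres, and multiply by a cut-off that vanishes near $K_r$ and equals $1$ outside a compact set. By \eqref{eq-kato}, the resulting functions satisfy the hypotheses of Lemma \ref{lem-L1}. So, outside a fixed compact set, $\int|\delta v|\,dx\leq C$ on every horizontal line.

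The function $\delta v$ solves $\delta v_{\tau\tau}+\delta v_\tau+(\beta\,\delta v)_{xx}=0$, where $\beta:=\int_0^1(1+(\tilde v+s\,\delta v)^2)^{-1}ds$ is bounded below and has bounded derivatives. Interior estimates bound $|\delta v|+|\nabla\delta v|$ by the $L^1$ norm of $\delta v$ on a unit disc. Hence
\begin{equation}\label{eq-lines}
\int\big(|\delta v|+|\nabla\delta v|\big)\,dx\leq C
\end{equation}
on horizontal lines outside a compact set. The integrand tends to zero as $|x|\to\infty$, locally uniformly in $\tau$.

By \eqref{eq-tau}, $\delta y_x=\delta v+\delta v_\tau$ and $\delta y_\tau=-(\beta\,\delta v)_x$. So $\delta y$ has uniformly bounded oscillation along horizontal rays, and its limits at $x=\pm\infty$ do not depend on $\tau$. Thus $\delta y$ is bounded, and corresponding points of the two translators are a bounded distance apart. By \eqref{eq-density}, their area elements differ by at most $C(|\delta v|+|\nabla\delta v|)\,dx\,d\tau$.

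Now let $\phi\in C^1_c(\C^2)$ and $t\in\R$. The integrals of $\phi$ over the two rescaled surfaces $L^\lambda_t$ involve an $(x,\tau)$-square of side $O(\lambda^{-1})$. The difference in position contributes $\lambda^2\cdot O(\lambda)\cdot O(\lambda^{-2})$. By \eqref{eq-lines}, the difference in area elements contributes $\lambda^2\cdot O(\lambda^{-1})$. The remaining compact set contributes $O(\lambda^2)$. So the two integrals differ by $O(\lambda)$, and the blow-downs agree.

\emph{Uncountably many are non-congruent.} The linear part of a rigid motion taking $L_c$ to $L_{c'}$ preserves the common blow-down at $t=0$. This contains at least two distinct planes through $\R e_2$, so there are only finitely many such linear isometries. It is therefore enough to show that $L_c$ and $L_{c'}$ are not translates when $c\neq c'$.

A translation between them preserves the range of $\im z_2$, so it adds a constant to $\Phi$. But the set of critical values of $\xi^k-c\xi$ has diameter a fixed multiple of $c^{k/(k-1)}$, and this multiple is positive because $k\geq3$. Hence $c=c'$.
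\end{proof}

\end{document}
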